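\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\db}{\overline\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title[Envelopes of holomorphy]{Envelopes of holomorphy on a complex space with log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32D10, 32C55, 32E10, 32Q20, 32W05}
\keywords{Envelope of holomorphy, Singularity, Cauchy-Riemann equation, K\"ahler-Einstein metric}

\begin{document}
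\begin{abstract}
We prove by $L^2$ methods that every open subset of a Stein space with log terminal singularities has a Stein envelope of holomorphy.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $X$ be a connected normal Stein space of dimension $n$, let $A=X_{\rm sing}$ and set $X^*=X\setminus A$. We assume that $X$ has \emph{log terminal singularities}: near each point there is an effective $\mathbb Q$-divisor $B$ such that the pair $(X,B)$ is Kawamata log terminal. Quotient, toric and rational Gorenstein singularities are examples. They need not be isolated. A \emph{domain over} $X^*$ is a connected complex manifold $V$ with a locally biholomorphic map $\pi:V\to X^*$. We call it \emph{pseudoconvex} if each point of $X^*$ has a neighborhood whose preimage is Stein. Nothing is required at the points of $A$, and $V$ may have infinitely many sheets.

\medskip\noindent When $A$ is empty, such a domain is Stein by the theorems of Oka and Docquier-Grauert \cite{DG}. We ask what becomes of this when $A$ is not empty. The answer is as follows.

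\begin{theorem}\label{main}
Let $V$ be a pseudoconvex domain over $X^*$. Then $V$ is the complement of an analytic subset of codimension at least $2$ in a normal Stein space $Z$. In particular, $\cO(V)=\cO(Z)$.
\end{theorem}

\noindent An \emph{envelope of holomorphy} of an open set $D\subset X$ is a Stein space that contains $D$ as an open subset, and to which each holomorphic function on $D$ extends uniquely.

\begin{corollary}\label{env}
Every open subset of $X$ has an envelope of holomorphy. For every domain $D$ over $X^*$, $\cO(D)$ is the algebra of holomorphic functions on a normal Stein space.
\end{corollary}

\noindent Some restriction on the singularities is necessary. Grauert \cite{Gr} found an open set without an envelope in a normal Stein threefold with one singular point; see \cite{Co,CD} for the history of the problem. The closest positive result known to us is that of Nemirovski \cite{Ne}, who treats global quotients of Stein manifolds by reductive groups. For the complement of an algebraic hypersurface in an affine log terminal variety, the corollary follows from the finite generation theorem of \cite{BCHM}. We make no use of the minimal model program. Note that the map $Z\to X$ can have fibers of positive dimension. This happens already when $D$ is the complement of a plane in the cone $z_1z_2=z_3z_4$.

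\medskip\noindent Forn\ae ss, \O vrelid and Vassiliadou \cite{FOV} solved the $\db$-equation on Stein spaces with arbitrary singularities for forms that vanish to high order on $A$, and $L^2$ estimates with a loss along $A$ give holomorphic convexity at regular boundary points \cite{FN}. Functions that vanish over $A$, however, say nothing about the part of $Z$ that lies there. To find it we solve $\db$ in a metric adapted to $V$. By exhaustion we may suppose that $\pi(V)\subset\subset X$. With $dd^c=i\partial\db$, and a volume form $\mu$ on $X^*$ of positive Ricci curvature and finite mass, we construct a smooth solution on $V$ of
\begin{equation}\label{KE}
(dd^c\varphi)^n=e^{\varphi}\mu,\qquad \omega:=dd^c\varphi>0.
\end{equation}
Then $\Ric\omega\ge-\omega$. This metric is in general incomplete, and $Z$ will be its completion. Write $\square=\tr_\omega dd^c$. The proof rests on two propositions.

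\begin{proposition}\label{grad}
For $\lambda\ge1$ and real $a\in C_c^\infty(V)$, the equation $\lambda w-\square w=a$ has a bounded solution with bounded gradient.
\end{proposition}

\noindent We shall deduce from this that the lower Ricci bound holds on all of $Z$ in the sense of metric measure spaces. H\"ormander's estimate then yields:

\begin{proposition}\label{sep}
The continuous functions on $Z$ that are holomorphic on $V$ separate the points of $Z$, and $Z$ is convex with respect to them.
\end{proposition}

\noindent The complex structure on $Z$ then comes from Bishop's extension theorem.

\medskip\noindent{\bf Remark:} The use of K\"ahler-Einstein completions to obtain results of birational type goes back to Song \cite{So}. Ricci bounds for such completions were proved on compact log terminal spaces by Sz\'ekelyhidi \cite{Sz}, under an approximation hypothesis, and by Guo, Song and Sturm \cite{GSS}. In these two papers the complex space is given in advance, whereas we have to produce it. Our proof of Proposition \ref{grad} combines Tsuji's iteration of Bergman kernels \cite{Ts}, the supercanonical weights of Tsuji and Demailly (see \cite{BD}), and the $L^{2/m}$ extension argument of Berndtsson and P\u aun \cite{BP}; for the plurisubharmonic variation of K\"ahler-Einstein metrics in compact families see also \cite{LPWZ}. Proposition \ref{sep} follows the plan of Donaldson and Sun \cite{DS} and of Liu and Sz\'ekelyhidi \cite{LS}, but a Poincar\'e lemma replaces their analysis of tangent cones.

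\medskip\noindent Section 2 contains the construction of $\varphi$, and Section 3 the proof of Proposition \ref{grad}. We study the completion in Section 4 and prove Proposition \ref{sep} in Section 5. Theorem \ref{main} is proved in Section 6. Corollary \ref{env} and other consequences are in Section 7, and Section 8 gives two extensions.

\section{Pointwise estimates for the potential}

\noindent Until the last paragraph of Section 6, all domains lie over a fixed open set $X_0\subset\subset X$. Let $z$ embed a connected neighborhood $X_1\subset\subset X$ of $\overline{X_0}$ as a subvariety of a polydisk. Functions and forms on $X^*$ are lifted to domains without change of notation. Up to the end of the proof of Proposition \ref{pot}, constants are independent of the domain.

\medskip\noindent For a sufficiently divisible $\nu$, take finitely many generators $\xi_j$ of the reflexive sheaf $\cO(-\nu K_X)$ on $X_1$ and put
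$$\mu=c\,e^{-|z|^2}\Big(\sum|\xi_j|^2\Big)^{-1/\nu}.$$
This is a smooth volume form off $A$, with $\Ric\mu\ge dd^c|z|^2$. It has locally finite mass, since $\mu\le C|\xi|^{-2/\nu}$ for a local generator $\xi$ of $\cO(-\nu(K_X+B))$.

By Hironaka's theorem there are nonzero $g_i\in\cO(X_1)$, finite in number, with $|g_i|\le1$ and common zero set $A$, whose blow-up $Y\to X_1$ has the following properties. It is smooth, the preimage $E=\bigcup E_j$ of $A$ has simple normal crossings, and $\mu$ is $\prod|\sigma_j|^{2a_j}$ times a smooth volume form. Here $|\sigma_j|$ is a smooth norm of the section defining $E_j$. Finiteness of the mass means that $a_j>-1$. Set
$$\ell=C-\log\sum|g_i|^2-|z|^2\ge1,\qquad \omega_Y=-dd^c\ell .$$
Then $\omega_Y$ extends to a K\"ahler metric on $Y$, and $|\log(\mu/\omega_Y^n)|\le C\ell$.

For a fixed large $C$ and small $\varepsilon$, the function $v=\sum|\sigma_j|^{2\varepsilon}-C\ell$ is plurisubharmonic (psh) and $(dd^cv)^n\ge c_\varepsilon\prod|\sigma_j|^{2\varepsilon-2}\omega_Y^n$. So $\psi=1+e^{\varepsilon v}$ is a bounded psh function, smooth off $A$, with $dd^c\psi\ge\varepsilon e^{\varepsilon v}dd^cv$. Since $a_j>-1$, we can choose $\varepsilon$, then $\varepsilon_0>0$ and the factor $c$ in $\mu$, so that
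\begin{equation}\label{psi}
(dd^c\psi)^n\ge e^{\psi+\varepsilon_0\ell}\mu .
\end{equation}

\medskip\noindent Let $W$ be a pseudoconvex domain. By \cite{DG}, $W\setminus\{g_i=0\}$ is Stein, and so is the part of $W$ over a coordinate ball of $Y$. We apply $L^2$ existence theorems on $W\setminus\{g_i=0\}$. The holomorphic functions so obtained will be locally square integrable on $W$, and hence extend to $W$.

Let $\delta_W(y)$ be the supremum of the radii $r\le r_0$ such that a neighborhood of $y$ is mapped biholomorphically onto the $\omega_Y$-ball of radius $r$ about $\pi(y)$. Here $r_0$ is small and fixed. Put $h=h_W=-\log\delta_W\ge1$. As $W$ has no points over $E$, we have $\ell\le Ch$. There is a locally Lipschitz psh function $\rho$ on $W$ with
\begin{equation}\label{oka}
|\rho-h+C_0\ell|\le C,\qquad |\nabla\rho|_{\omega_Y}\ge ce^h-e^{C\ell}\quad\text{a.e.}
\end{equation}
Indeed, let $\delta_j$ be the Euclidean boundary distances over finitely many coordinate balls. By Oka's lemma, $-\log\delta_j$ is psh. Its Euclidean gradient has length $1/\delta_j$ a.e., and over smaller balls it differs from $h$ by a bounded amount. We take $\rho=\max_j(-\log\delta_j+\chi_j)-C_0\ell$ with the usual fixed patching functions $\chi_j$.

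\medskip\noindent A \emph{subsolution} is a locally bounded psh function $u$ with $(dd^cu)^n\ge e^u\mu$. It is equivalent to require this inequality of each $C^2$ function touching $u$ from above, at the point of contact \cite{EGZ}.

\begin{lemma}\label{sub}
{\rm (a)} A subsolution on the ball of radius $\delta_W(y)/2$ about $y$ satisfies $u(y)\le Ch(y)$.

{\rm (b)} There is a subsolution $u\ge h-C\ell$ on $W$.
\end{lemma}

\begin{proof}
(a) On a coordinate ball $\{|x|<r\}$ about $y$, with $r$ a small fixed multiple of $\delta_W(y)$, the density of $\mu$ is at least $e^{-Ch(y)}$. Compare $u$ with the supersolution $-(n+1)\log(r^2-|x|^2)+C'h(y)$.

(b) Let $\chi(t)=(t+\sqrt{1+t^2})/2$ and $u=\chi(\rho)-C'\ell$, $C'\ge1$. Then
$$(dd^cu)^n\ge\omega_Y^n+\chi''(\rho)\,i\partial\rho\wedge\db\rho\wedge\omega_Y^{n-1},\qquad \chi''(\rho)\ge ch^{-3}.$$
Where $h/\ell$ is large, \eqref{oka} shows that the second term is at least $ce^h\omega_Y^n$. Thus $(dd^cu)^n\ge e^{h-C\ell}\mu$ everywhere, with $C$ independent of $C'$. Since $\rho\le\chi(\rho)\le h+C$, it suffices to take $C'$ large.
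\end{proof}

\noindent If $\mu(W)<\infty$, then $h$ is an exhaustion function, because $\{h\le C\}$ can contain the centers of only finitely many disjoint balls of a fixed small radius.

\begin{proposition}\label{pot}
If $\mu(W)<\infty$, there is a largest subsolution $\varphi$ on $W$. It is smooth, solves \eqref{KE}, and satisfies
\begin{equation}\label{bounds}
\max(1,h-C\ell)\le\varphi\le Ch,\qquad e^{-Ch}\omega_Y\le\omega\le e^{Ch}\omega_Y .
\end{equation}
\end{proposition}

\noindent This is an analogue of smoothness on the ample locus of a big class, for which see \cite{GM}. We solve on a Stein open subset, and use a penalty term, in the manner of Berman \cite{Be}, to keep a pole from forming on its complement.

\begin{proof}
Fix $g=g_i$ and $M=W\setminus\{g=0\}$. A Whitney partition of unity gives a smooth $\tilde h$ with $h\le\tilde h\le h+C$ whose first two derivatives are bounded by $e^{Ch}$. Then $h_g=\tilde h-\log|g|^2$ exhausts $M$, and $h_M\le Ch_g$. By Lemma \ref{sub}(a) we can fix $C_1$ so that subsolutions on $W$ are at most $C_1\tilde h-1$, and subsolutions on $M$ are at most $C_1h_g-1$.

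Let $\kappa$ be smooth and convex, with $\kappa(t)=0$ for $t\le0$ and $\kappa(t)=t-1$ for $t\ge2$. For $R\ge1$ put $f_R=C_1\tilde h+2C_1\kappa(h_g-R)$. Then
$$dd^cf_R\le e^{Ch_g}\omega_Y,\qquad f_R\ge C_1h_g\ \text{ where }h_g\ge2R+2 .$$
Let $\beta(t)=e^{t-1/t}$ for $t>0$ and $\beta(t)=0$ otherwise. It is smooth and convex, and $\beta\le\beta'$. Take a cut-off function $\zeta$ equal to $1$ on $\{h_g\le2R+2\}$ and supported in $\{h_g<2R+3\}$. On a strongly pseudoconvex $\Omega\subset\subset M$, large depending on $R$, we consider
\begin{equation}\label{pen}
(dd^cu)^n=e^{u+R\zeta\beta(u-f_R)}\mu,\qquad u\to+\infty\ \text{ at }\partial\Omega .
\end{equation}
By Lemma \ref{sub}(a), any solution has $u<f_R$ on $\{2R+2\le h_g\le2R+3\}$. So near each point either $\zeta=1$ or the penalty term vanishes.

Without the penalty term, Cheng and Yau \cite{CY} give a solution $u_0=-(n+1)\log d+O(1)$, where $d$ is the distance to $\partial\Omega$. The metric $dd^cu_0=O(d^{-2})$ is complete and has bounded geometry. Their continuity method solves \eqref{pen}, with $u-u_0$ bounded and $dd^cu$ comparable to $dd^cu_0$, if we multiply the penalty term by a parameter in $[0,1]$. Indeed, the linearized operator is a Laplacian minus a bounded function $\ge1$, and the maximum principle gives $u_0-C_{R,\Omega}\le u\le u_0$. The Laplacian estimate needs only a lower bound for the Laplacian of the penalty term, which holds because $\beta$ is convex and increasing. Higher estimates follow from the Evans-Krylov and Schauder theories.

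A subsolution $v$ on $W$ satisfies $v\le u$, since at a positive maximum of $v-u$ the penalty term would vanish. By Lemma \ref{sub}(b) we can therefore fix $C_2\ge1$ with
$$b:=u+C_2\ell-\log|g|^2\ge h_g .$$
Write $\omega_u=dd^cu$, $S=\tr_{\omega_Y}\omega_u$ and $S'=\tr_{\omega_u}\omega_Y$. For a large constant $\Lambda$, the function $Q=\log S-\Lambda b$ tends to $-\infty$ at $\partial\Omega$. Consider a point where it is maximal. If $S\le e^{C_3h_g}$ there, with $C_3$ large and $\Lambda\ge C_3$, then $Q\le0$. Otherwise the bounds for $dd^cf_R$ and $dd^c\log(\mu/\omega_Y^n)$ give
$$\square_{\omega_Y}\log(\omega_u^n/\omega_Y^n)\ge(1+R\zeta\beta')S/2 .$$
The Aubin-Yau inequality
$$\square_{\omega_u}\log S\ge S^{-1}\square_{\omega_Y}\log(\omega_u^n/\omega_Y^n)-CS'$$
then yields $R\zeta\beta'/2+(\Lambda-C)S'\le n\Lambda$. So $S'$ and $R\zeta\beta$ are bounded at this point. Hence $S\le C\omega_u^n/\omega_Y^n\le e^{u+C\ell}$, and $Q\le C$ once $\Lambda$ is large. We conclude that $\log S\le C+\Lambda b$ on $\Omega$, uniformly in $R$.

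Let $R\to\infty$, with $\Omega$ exhausting $M$. A subsequence of the solutions converges in $C^1_{\rm loc}(M)$ to a subsolution $\varphi$ with $dd^c\varphi\le e^{Ch_g}\omega_Y$. As $R\beta(u-f_R)$ stays locally bounded, $\varphi\le C_1\tilde h$. Thus $\varphi$ extends to a subsolution on $W$, which is the largest one. But then $\varphi\le C_1\tilde h-1$, so on each compact subset of $M$ the penalty term is eventually zero. The Evans-Krylov and Schauder estimates show that $\varphi$ is a smooth solution on $M$. Now $\varphi$ does not depend on $i$, and $\max_i|g_i|^2\ge ce^{-\ell}$. This gives smoothness on $W$ and the upper bound for $\omega$. The other bounds follow from \eqref{psi}, Lemma \ref{sub} and the equation.
\end{proof}

\noindent We return to $V$. Let $V_s\subset\subset V$, $s\ge1$, be connected open sets exhausting $V$, with $V_s\subset\subset V_t$ for $s<t$. Let $W_s$ be the interior of the intersection of all pseudoconvex open subsets of $V$ containing $V_s$. By Oka's lemma it is pseudoconvex, and by minimality it is connected. Sublevel sets of psh functions are pseudoconvex, so
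\begin{equation}\label{maxW}
\sup_{W_s}u=\sup_{V_s}u<\infty\quad\text{for every psh function $u$ on $W_t$, $t>s$.}
\end{equation}

\begin{lemma}\label{finite}
$\mu(W_s)<\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $V$ and $s$. By \eqref{oka} and \eqref{maxW}, $h_V\le C\ell$ on $W_s$. Let $y_1,\dots,y_N\in W_s$ lie over one point $x$. The set $\{|z-z(x)|<e^{-C\ell(x)}\}$ lifts to disjoint neighborhoods of the $y_j$ in $V$. We correct a cut-off function on the $j$-th of them by H\"ormander's estimate for the measure $|z-z(x)|^{-2n}\mu$. This gives $f_j\in\cO(V)$ with $f_j(y_i)=\delta_{ij}$ and $|f_j|\le e^{C\ell(x)}$ on $V_{s+1}$.

Cover $\overline{V_s}$ by finitely many coordinate balls whose doubles lie in $V_{s+1}$. Some $f=\sum c_jf_j$ with $\max|c_j|=1$ vanishes to order $m\ge cN^{1/n}-1$ at all the centers. By \eqref{maxW} and the Schwarz lemma, $1\le\sup_{V_s}|f|\le2^{-m}Ne^{C\ell(x)}$. Hence $N\le C\ell(x)^n$. Finally $\int_{X_0}\ell^n\mu<\infty$.
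\end{proof}

\noindent Let $\varphi_s$ be the largest subsolution on $W_s$, and $\omega_s=dd^c\varphi_s$. The $\varphi_s$ decrease with $s$. By \eqref{bounds} and interior regularity, they converge smoothly on compact sets to a solution $\varphi$ of \eqref{KE} on $V$, which satisfies \eqref{bounds} with $h=h_V$. This is the potential of the introduction.

\section{Proof of Proposition \ref{grad}}

\noindent We begin with a maximum principle, valid for $W=V$ and for $W=W_s$ with their respective metrics.

\begin{lemma}\label{omori}
Let $\lambda>0$ and let $v$ be upper semicontinuous and bounded above on $W$. If $\square v\ge\lambda v$ on $\{v>0\}$, in the sense of test functions from above, then $v\le0$.
\end{lemma}

\begin{proof}
For a suitable $C$, the function $b=\varphi+C\ell$ satisfies $b\ge h$ and $\square b\le n$. If $v(y_0)>0$, then $\sup(v-\varepsilon b)\ge v(y_0)/2$ for small $\varepsilon$. On a maximizing sequence $h$ is bounded, so by \eqref{bounds} its points are centers of coordinate balls on which $\omega$ is uniformly comparable to the Euclidean metric. Adding $\eta$ times a fixed bump function on one of these balls creates a local maximum. There we get $\lambda(v(y_0)/2-\eta)\le n\varepsilon+C_\varepsilon\eta$, which is false for small $\varepsilon$ and $\eta$.
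\end{proof}

\noindent Solving Dirichlet problems on an exhaustion gives a solution of $\lambda w-\square w=a$ with $|w|\le\sup|a|$. Choose $C_a>0$ and a disk $\mathbb D\subset\mathbb C$ about $0$, depending only on $a$, such that
$$F(y,\tau)=a(y)\re\tau+C_a|\tau|^2$$
satisfies $dd^cF\ge-dd^c|z|^2$ on $V\times\mathbb D$. Then $F-\log\mu$ is psh in local coordinates. We shall prove that on each $W_s$ containing the support of $a$,
\begin{equation}\label{lip}
|\partial w|^2_\omega\le4C_a .
\end{equation}
The proposition follows on letting $s\to\infty$. So for the rest of this section $W=W_s$ and $\varphi=\varphi_s$. The idea is to perturb \eqref{KE} by $F$, to find a subsolution that is psh in $(y,\tau)$, and to read \eqref{lip} from its Levi form.

\medskip\noindent Let $\Psi=\Psi^0+F$, where $\Psi^0$ is psh and locally bounded on $W\times\mathbb D$, and uniformly Lipschitz in $\tau$. Define
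$$P\Psi(y,\tau)=\sup\Big\{v(y):\ v\text{ psh on }W,\ \int_We^{v-\Psi_\tau}\mu\le1\Big\}.$$

\begin{lemma}\label{psh}
$P\Psi$ is psh on $W\times\mathbb D$.
\end{lemma}

\begin{proof}
For fixed $\tau$ there are competitors, since $\mu(W)<\infty$. They are locally uniformly bounded above and closed under $L^1_{\rm loc}$ limits. So $P\Psi$ is psh in $y$. It has the same Lipschitz constant in $\tau$ as $\Psi$. It remains to prove the sub-mean inequality along a holomorphic graph $\tau\mapsto y(\tau)$ over a disk $\mathbb D'\subset\subset\mathbb D$ with center $\tau_0$.

Let $v$ be a competitor at $\tau_0$ that is finite at $y_0=y(\tau_0)$. The Ohsawa-Takegoshi theorem for a point gives $f\in\cO(W)$ with $f(y_0)=1$ and $\int|f|^2e^{-(m-1)v-\Psi_{\tau_0}}\mu\le Ce^{-(m-1)v(y_0)}$, where $C$ is independent of $m$. By H\"older's inequality,
$$I_0:=\int_W|f|^{2/m}e^{-\Psi_{\tau_0}}\mu\le C^{1/m}e^{-(1-1/m)v(y_0)} .$$
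For $G\in\cO(W\times\mathbb D')$ let $I(G)$ be the mean over $\mathbb D'$ of $\int_W|G_\tau|^{2/m}e^{-\Psi_\tau}\mu$. The constant extension $G_0$ of $f$ has $I(G_0)<\infty$. We use the extension theorem with optimal constant \cite{GZ}: on the product of a Stein manifold and a disk, a top form on the central fiber, with values in a semipositive line bundle, has an extension whose mean squared fiber norm is at most its own squared norm. Applied to $|G_j|^{2/m-2}e^{-\Psi}\mu$, and followed by H\"older's inequality, it gives an extension $G_{j+1}$ of $f$ with $I(G_{j+1})\le I_0^{1/m}I(G_j)^{1-1/m}$. Hence $\limsup I(G_j)\le I_0$. By the definition of $P$,
$$\tfrac2m\log|G_j(y(\tau),\tau)|\le P\Psi(y(\tau),\tau)+\log\int_W|G_{j,\tau}|^{2/m}e^{-\Psi_\tau}\mu .$$
The left side is subharmonic and vanishes at $\tau_0$. By Jensen's inequality, the mean of $P\Psi(y(\tau),\tau)$ is at least $-\log I_0$. Now let $m\to\infty$.
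\end{proof}

\noindent Put $c_k=k^n/(n!(2\pi)^n)$. For a positive Hermitian form $H$ on $\mathbb C^n$,
\begin{equation}\label{gauss}
\int e^{-kH}(dd^cH)^n=1/c_k .
\end{equation}
With $C_4=\sup|F|$ and $k>\lambda$, consider the monotone operator
$$\mathcal T_ku=\max\Big\{\varphi-C_4,\ \frac1k\Big(P\big((k-\lambda)u+(\lambda-1)\varphi+F\big)-\log c_k\Big)\Big\}.$$

\medskip\noindent\emph{Step 1: a fixed point.} Cover $W$ by relatively compact coordinate balls $B=\{|x|<1\}$, and let $\Phi_B=C_B-2n\log(1-|x|^2)$. If $C_B$ is large, independently of $k$, then $u\le\Phi_B$ on $B$ implies $\mathcal T_ku\le\Phi_B$ on $B$. To see this, let $l$ be the affine Taylor polynomial of $\Phi_B$ at $x_0$. On the ball of radius $(1-|x_0|^2)/(4\sqrt k)$ about $x_0$ we have $\Phi_B\le l+C/k$. The sub-mean inequality for $e^{v-(k-\lambda)l}$ on this ball shows that each competitor satisfies
$$v(x_0)\le(k-\lambda)\Phi_B(x_0)+\log c_k-2n\log(1-|x_0|^2)+C',$$
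with $C'$ independent of $k$ and $C_B$. As $\lambda\ge1$, the assertion follows.

Let $L$ be the Lipschitz constant of $F$ in $\tau$. By Lemma \ref{psh}, $\mathcal T_k$ preserves the class of psh functions $u\ge\varphi-C_4$ on $W\times\mathbb D$ that are $L$-Lipschitz in $\tau$ and lie below all the $\Phi_B$. Let $u_k$ be the regularized supremum of the members of this class with $u\le\mathcal T_ku$. Both $u_k$ and $\mathcal T_ku_k$ are such members, so $u_k=\mathcal T_ku_k$. Along a subsequence, $u_k$ converges in $L^1_{\rm loc}$ to a psh function $U$. By the Lipschitz bound it also converges on each slice.

\medskip\noindent\emph{Step 2: an upper bound.} We claim that for each $\tau$,
\begin{equation}\label{visc}
(dd^cU_\tau)^n\ge e^{\lambda U_\tau-(\lambda-1)\varphi-F_\tau}\mu .
\end{equation}
Let $q$ touch $U_\tau$ strictly from above at $y_0$. If $U_\tau(y_0)=\varphi(y_0)-C_4$, then $dd^cq\ge\omega$ at $y_0$, which suffices. Otherwise, by Hartogs' lemma, $u_k-q$ has local maxima at points $y_k\to y_0$ with $u_k(y_k)\to U_\tau(y_0)$, and there $u_k$ equals the second entry in $\mathcal T_k$. Take a positive Hermitian form $H$ with $dd^cH>dd^cq(y_0)$. On a fixed small ellipsoid $\{H(x-y_k)<\eta\}$ we have
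$$u_k\le u_k(y_k)+\re Q_k+H(x-y_k),$$
where $Q_k$ is a holomorphic polynomial vanishing at $y_k$. Apply the sub-mean inequality to $e^{v-(k-\lambda)\re Q_k}$ with the weight $e^{-(k-\lambda)H}$. By \eqref{gauss},
$$ku_k(y_k)\le\big((k-\lambda)u_k+(\lambda-1)\varphi+F\big)(y_k)+\log\frac{(dd^cH)^n}{\mu}(y_0)+\varepsilon,$$
where $\varepsilon$ is as small as we like for small $\eta$ and large $k$. This proves \eqref{visc}.

By \eqref{visc}, $\max(\varphi,U_\tau-C_4)$ is a subsolution. As $\varphi$ is the largest one, $G=U_\tau-\varphi$ is bounded. The arithmetic-geometric mean inequality gives
$$\square G\ge n\big(e^{(\lambda G-F_\tau)/n}-1\big)\ge\lambda G-F_\tau.$$
Lemma \ref{omori}, applied to $G-w\re\tau-C_a|\tau|^2$, now shows that
\begin{equation}\label{upper}
U\le\varphi+w\re\tau+C_a|\tau|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: equality for $\tau=0$.} We work on this slice, where $F=0$. Let $q=(1-\varepsilon)\varphi-\varepsilon C\ell$, so that $\varphi-q\ge\varepsilon h$ and $(dd^cq)^n\ge(1-\varepsilon)^ne^\varphi\mu$. Put $m_k=\inf(u_k-q)$, and choose $y_k$ where this infimum is attained up to $k^{-2}$. Since $u_k-q\ge\varepsilon h-C_4$ and $m_k$ is bounded above, the $y_k$ stay in a compact set.

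Let $H_k$ be the Levi form of $q$ at $y_k$, regarded as a function in coordinates centered at $y_k$. On a ball $B_k$ of fixed radius about $y_k$, the function $q-(1-\varepsilon)H_k$ is psh. On $\partial B_k$ we have $(1-\varepsilon)H_k\ge2\eta$ for a fixed $\eta>0$. Define $u'=u_k-\eta$ off $B_k$, and
$$u'=\max\{u_k-\eta,\ q+m_k-(1-\varepsilon)H_k\}\quad\text{on }B_k.$$
Then $u'$ is psh and $u'(y_k)\ge u_k(y_k)-k^{-2}$. By \eqref{gauss},
\begin{align*}
I:=\int_We^{(k-\lambda)(u'-u_k)}\mu&\le e^{-(k-\lambda)\eta}\mu(W)+\int_{B_k}e^{-(k-\lambda)(1-\varepsilon)H_k}\mu\\
&\le(1+o(1))(1-\varepsilon)^{-2n}c_k^{-1}e^{-\varphi(y_k)} .
\end{align*}
Using the competitor $(k-\lambda)u'+(\lambda-1)\varphi-\log I$ in $u_k=\mathcal T_ku_k$, we find
$$\lambda(u_k-\varphi)(y_k)\ge2n\log(1-\varepsilon)-o(1).$$
As $\varphi\ge q$, this gives $m_k\ge2n\log(1-\varepsilon)-o(1)$. Letting $k\to\infty$ and $\varepsilon\to0$, we obtain $U_0\ge\varphi$.

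\medskip\noindent So the right side of \eqref{upper} touches the psh function $U$ from above along $\tau=0$. Its Levi form is therefore nonnegative there, and this is \eqref{lip}. \qed

\section{The metric completion}

\noindent Let $W$ be $V$ or one of the $W_s$. Normalize the Riemannian metric $\mathbf g$ of $\omega$ so that $\Delta=2\square$. Then $\Ric\ge-\mathbf g$ and $\Delta\varphi=2n$. Let $\widehat W$ be the completion, with the Riemannian measure extended by zero, and let $Z=\widehat V$. Balls $B_r(p)$ are taken in $\widehat W$. The sets $B_r(p)\cap W$ are connected, because distances are measured along paths in $W$.

\begin{proposition}\label{rcd}
$C_c^\infty(W)$ is dense in the Sobolev space $H^1(W)$, and $\widehat W$ is an ${\rm RCD}^*(-1,2n)$ space.
\end{proposition}

\begin{proof}
By Lemma \ref{omori}, a bounded solution of $\Delta v=v$ vanishes. So $W$ is stochastically complete, and the maximum principle holds for bounded subsolutions of the heat equation \cite{Gri}. If $u\in H^1$ is bounded, then its component orthogonal to $C_c^\infty$ is a bounded solution of $\Delta v=v$, being a limit of solutions of Dirichlet problems with boundary values $u$. This proves the density. It follows that the Cheeger energy of $\widehat W$ is the Dirichlet integral on $H^1(W)$. Clearly a function with $|\nabla u|\le1$ is $1$-Lipschitz.

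Let $R_\lambda=(\lambda-\Delta)^{-1}$. For $\lambda\ge2$ and $a\in C_c^\infty(W)$, the function $w=R_\lambda a$ has bounded gradient by Section 3. Bochner's formula gives $\Delta|\nabla w|\ge(\lambda-1)|\nabla w|-|\nabla a|$ where $\nabla w\ne0$. So $|\nabla R_\lambda a|\le R_{\lambda-1}|\nabla a|$ by Lemma \ref{omori}. This extends to $a\in H^1$ by density. Iterating it, we get $|\nabla H_ta|\le e^tH_t|\nabla a|$ for the heat semigroup $H_t=\lim_m(\frac mtR_{m/t})^m$.

For $a\in C_c^\infty$ and $u=H_ta$, Bochner's formula shows that
$$e^{-2t}|\nabla u|^2+\frac{1-e^{-2t}}{2n}(\Delta u)^2$$
is a subsolution of the heat equation, and we now know that it is bounded. Therefore
\begin{equation}\label{BL}
|\nabla H_ta|^2+\frac{e^{2t}-1}{2n}(\Delta H_ta)^2\le e^{2t}H_t|\nabla a|^2,
\end{equation}
and by density this holds on $H^1$. Next take $0\le a\le\frac12$, $a\not\equiv0$, and $u=H_ta+\varepsilon$. Hamilton's function \cite{Ha}
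$$\frac{t}{1+2t}\,\frac{|\nabla u|^2}{u}+u\log u$$
is likewise a subsolution, bounded for $t\le1$, and hence is nonpositive. So $\sqrt{-\log H_1a}$ is Lipschitz. As $H_1a$ is integrable, $\int e^{-C\dist(y_0,\cdot)^2}<\infty$.

By \cite[Theorem 7]{EKS}, a metric measure space of full support is ${\rm RCD}^*(-1,2n)$ if it has quadratic Cheeger energy, this integrability, the above Lipschitz property and the Bakry-Ledoux estimate. The latter is \eqref{BL} with $e^{2t}-1$ replaced by the smaller number $4t^2/(1-e^{-2t})$.
\end{proof}

\noindent The following facts about such spaces will be used, on balls of bounded radius and with constants depending only on $n$.

\smallskip\noindent i) Closed balls are compact. The Bishop-Gromov inequality and the Laplacian comparison for the distance hold \cite{CS,Gi}.

\noindent ii) The Poincar\'e and Sobolev inequalities hold. Hence so do Moser's mean value inequality for subsolutions, with any positive exponent, and the weak Harnack inequality for supersolutions \cite{Ra,St}.

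\noindent iii) If $\Delta u=c$ on $B_{2r}$, then $|\nabla u|\le C(r^{-1}\sup|u|+r|c|)$ on $B_r$ \cite{Ji}.

\noindent iv) There are cut-off functions for $B_r\subset B_{2r}$ with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ \cite{MN}.

\begin{lemma}\label{remove}
Let $U\subset\widehat W$ be open. The word ``locally'' refers to $U$.

{\rm (a)} A locally bounded function that is locally Lipschitz on $U\cap W$ and satisfies $\Delta u\ge v$ there, with $v$ locally bounded, satisfies this weakly on $U$.

{\rm (b)} A $1$-form $\alpha$ of bounded support with $\alpha,\nabla\alpha\in L^2$ is a limit in this norm of smooth forms with compact support in $W$. These can be taken uniformly bounded if $\alpha$ is bounded.

{\rm (c)} If $u\in H^1_{\rm loc}(U)$ and $\Delta u\in L^2_{\rm loc}(U)$, then $\Hess u\in L^2_{\rm loc}(U)$.

{\rm (d)} If $f\in L^2_{\rm loc}(U)$ is holomorphic on $U\cap W$, then $f$ is harmonic and locally Lipschitz on $U$.
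\end{lemma}

\begin{proof}
By the density statement, there are $\eta_j\in C_c^\infty(W)$ with $0\le\eta_j\le1$ and $\eta_j\to1$ in $H^1$ on a given ball. Part (a) follows from Caccioppoli's inequality with these cut-offs. For (b), replace $\alpha$ by $\min(1,M/|\alpha|)\alpha$ with $M$ large, multiply by $\eta_j$ and smooth.

(c) Let $w=R_2a$ with $a\in C_c^\infty(W)$. For $\eta$ of compact support in $W$, Bochner's formula gives
$$\int\eta^2|\Hess w|^2\le C\int\eta^2\big((\Delta w)^2+|\nabla w|^2\big)+C\int|\nabla\eta|^2|\nabla w|^2 .$$
As $\nabla w\in L^2\cap L^\infty$, we may let $\eta\to1$. Such $w$ form a core for $\Delta$, so the Hessian of every function in the domain of $\Delta$ is in $L^2$. Apply this to $\chi u$, with $\chi$ as in iv).

(d) Let $w$ be in the domain of $\Delta$, and let $\chi$ be as in iv), supported in $U$. By (c) and (b), $\db(\chi w)$ is a limit of forms with compact support in $W$. Since $\db f=0$, it follows that $\int f\Delta(\chi\bar w)=0$. Hence $|\int\chi f\Delta\bar w|\le C\|w\|_{H^1}$, so $\chi f\in H^1$ by the spectral theorem. Thus $f$ is weakly harmonic on $U$, and ii), iii) apply.
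\end{proof}

\noindent Fix $y_0\in V_1$. From now on we use only those $s$ at which the monotone function $s\mapsto\varphi_s(y_0)$ is continuous.

\begin{lemma}\label{gradphi}
$|\nabla\varphi|\le C\varphi$ on $W$, with $C=C(n)$. In particular $\varphi$ extends continuously to $\widehat W$.
\end{lemma}

\begin{proof}
It suffices to treat $W=W_s$. As $t\downarrow s$, the $\varphi_t$ increase on $W_s$ to a smooth solution that is at most $\varphi_s$ and agrees with it at $y_0$. By the strong maximum principle it equals $\varphi_s$. Each $\varphi_t$ is bounded on $W_s$ by \eqref{maxW}, so it is subharmonic on $\widehat W_s$ by Lemma \ref{remove}(a). The functions $v=\min(\varphi_s,M)$, $M\ge1$, satisfy $\Delta v\le2nv$ on $\widehat W_s$. By ii), for some $\gamma>0$ and all $y\in W_s$,
$$\sup_{B_1(y)}\varphi_t\le C\Big(\frac1{\vol B_2(y)}\int_{B_2(y)}\varphi_s^\gamma\Big)^{1/\gamma}\le C'\varphi_s(y).$$
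Let $t\downarrow s$ and apply Lemma \ref{remove}(a) and iii).
\end{proof}

\begin{lemma}\label{noncollapse}
Let $p\in\widehat W$, $\varphi(p)\le T$ and $r\le1$. Then $B_r(p)$ contains a point of $W$ where $\ell+h\le C(T,r)$, and $\vol B_r(p)\ge c(T)r^{2n}$. The constants do not depend on $W$.
\end{lemma}

\begin{proof}
By \eqref{psi} and \eqref{KE}, $\square\psi\ge ne^{(\varepsilon_0\ell-\varphi)/n}$. Since $\psi$ is bounded, Lemma \ref{remove}(a) and iv) show that the mean of $\square\psi$ on $B_{r/2}(p)$ is at most $Cr^{-2}$. On this ball $\varphi\le CT$. So $\ell$, and with it $h\le\varphi+C\ell$, is bounded at some point of the ball. For $r=1$, \eqref{bounds} gives a lower bound for the volume near that point. For smaller $r$ we use i).
\end{proof}

\section{Proof of Proposition \ref{sep}}

\noindent Fix $T$, and let $p\in Z$ with $\varphi(p)\le T$. Constants may depend on $T$, but not on $p$. Balls are centered at $p$, and $q_0=\dist(p,\cdot)^2/2$ in whichever metric is being used. We say that $r$ is an \emph{$(R,\delta)$-good scale} if $(Rr)^2\le\delta$ and, in the metric $r^{-2}\omega$, there is a function $q$ on $B_R$ with
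\begin{equation}\label{good}
\Delta q=2n,\quad|q-q_0|\le\delta,\quad|\nabla q|\le C(n)R,\quad\int_{B_R}|\Hess q-\mathbf g|^2\le\delta .
\end{equation}
Here $R\ge1$ and $0<\delta<1$. The next lemma is the construction of Cheeger and Colding \cite{CC}.

\begin{lemma}\label{scales}
The number of $j\ge0$ for which $2^{-j}$ is not $(R,\delta)$-good is bounded in terms of $R$, $\delta$ and $T$.
\end{lemma}

\begin{proof}
The ratio $\vartheta(r)$ of $\vol B_r$ to the volume of the model ball is monotone. It lies in $[c(T),1]$ for $r\le1$; the upper bound holds at points of $V$, and so everywhere by continuity. Given $\eta>0$, all but a bounded number of the $r=2^{-j}$ therefore satisfy $r<\eta$ and $\vartheta(\eta r)-\vartheta(r/\eta)<\eta$. We show that these are good when $\eta$ is small. By scaling we may take $R=1$. Below, $o(1)$ refers to $\eta\to0$.

In the rescaled metric, $\vol B_t=ct^{2n}+o(1)$ for $t\le3$, and $\Delta q_0\le2n+o(1)$ on $B_3$. For a cut-off function $\zeta$ of the distance, the volume formula gives $-\int\langle\nabla\zeta,\nabla q_0\rangle=2n\int\zeta+o(1)$. So the measure $\Delta q_0-2n$ has total variation $o(1)$ on $B_2$. Solve $\Delta q=2n$ with $q-q_0\in H^1_0(B_2)$. By ii), $q$ is uniformly bounded, and hence $\int|\nabla(q-q_0)|^2=o(1)$. By iii), $q$ is uniformly Lipschitz on $B_{3/2}$, and so $|q-q_0|=o(1)$ there. Finally, Bochner's formula gives
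$$\Delta\big(\tfrac12|\nabla q|^2-q\big)\ge|\Hess q-\mathbf g|^2-o(1).$$
The function in parentheses is bounded and is $o(1)$ in $L^1(B_{3/2})$. We conclude by Lemma \ref{remove}(a), applied with the right side truncated, and iv).
\end{proof}

\noindent Let $J$ act on $1$-forms so that $u+i\gamma$ is holomorphic exactly when $d\gamma=Jdu$. We measure the failure of a real function $u$ to have a conjugate by
$$\cD(u,t)^2=\inf_{\gamma\in H^1_{\rm loc}(B_t)}\ \frac1{\vol B_t}\int_{B_t}|Jdu-d\gamma|^2 .$$

\begin{lemma}\label{poincare}
There is $R_0$ such that for each $R\ge R_0$ there are $\delta_R>0$ and $C_R$ with the following property. Suppose that $r$ is $(R,\delta_R)$-good, and use the metric $r^{-2}\omega$. If $u$ is Lipschitz on $B_R$ and $\Delta u$ is constant, then
$$\cD(u,1)\le R^{-2}\cD(u,R)+C_R\|dd^cu\|_{L^2(B_R)} .$$
\end{lemma}

\begin{proof}
Let $I(t)=\inf_\gamma\int_{B_t}|Jdu-d\gamma|^2e^{-q}$ and $N=\|dd^cu\|_{L^2(B_R)}$. We claim that, if $\delta_R$ is small,
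\begin{equation}\label{decay}
I(t)\le C(n)t^{-2}I(3t)+CN^2\qquad(1\le t\le R/3).
\end{equation}
Applying this $n+3$ times gives $I(3^{-n-3}R)\le CR^{-2n-6}I(R)+CN^2$. Since $\vol B_R\le CR^{2n}$ and $\vol B_1\ge c$, we get $\cD(u,1)^2\le CR^{-6}\cD(u,R)^2+CN^2$, and the lemma follows.

To prove \eqref{decay}, let $\theta=Jdu-d\gamma$ realize $I(3t)$; a minimizer exists by the Poincar\'e inequality. Then $|d\theta|\le C|dd^cu|$ and $\dv(e^{-q}\theta)=0$. As $\dv Jdu=0$, we have $\Delta\gamma=-\theta(\nabla q)\in L^2$. So $\nabla\theta\in L^2_{\rm loc}(B_{3t})$ by Lemma \ref{remove}(c). Put $S^2=I(3t)+N^2$, which we may suppose positive. By Lemma \ref{remove}(b), Bochner's identity for $1$-forms applies to cut-offs of $\theta$. Together with the Sobolev inequality it gives, for some $\sigma=\sigma(n)>0$,
\begin{equation}\label{theta}
\|\nabla\theta\|_{L^2(B_{2t})}+\|\theta\|_{L^{2+\sigma}(B_{2t})}\le C_RS .
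\end{equation}

Let $\zeta$ be a cut-off function for $B_t\subset B_{2t}$ with $|\nabla\zeta|\le1/t$. For large $L$, let $\xi$ equal $1$ where $|\theta|\le LS$, equal $0$ where $|\theta|\ge Le^LS$, and be affine in $\log|\theta|$ in between. Then $|\nabla\xi||\theta|\le|\nabla\theta|/L$. The form $\alpha=\zeta\xi\theta$ is bounded and $\Hess q\in L^2$. So Lemma \ref{remove}(b) justifies the weighted Bochner inequality
$$\int(\Ric+\Hess q)(\alpha,\alpha)e^{-q}\le\int\big(|d\alpha|^2+|e^q\dv(e^{-q}\alpha)|^2\big)e^{-q}.$$
By \eqref{theta}, the right side is at most $CN^2+C(n)t^{-2}I(3t)+C_RL^{-2}S^2$. By \eqref{good} and $\Ric\ge-\delta_R\mathbf g$, the left side is at least $\int|\alpha|^2e^{-q}-C_{R,L}\sqrt{\delta_R}\,S^2$. By \eqref{theta} again, $\int|\alpha|^2e^{-q}\ge I(t)-C_RL^{-\sigma}S^2$. Choose $L$ and then $\delta_R$ so that the three error terms add up to at most $R^{-2}S^2$. This proves \eqref{decay}.
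\end{proof}

\begin{lemma}\label{camp}
In the metric $\omega$ we have $\cD(\varphi,r)\le Cr$ for $r\le1$.
\end{lemma}

\begin{proof}
Put $e(r)=\cD(\varphi,r)/r$. Then $e(1)\le C$ by Lemma \ref{gradphi}. In the metric $r^{-2}\omega$ we have $\cD(r^{-2}\varphi,t)=t\,e(tr)$, and $dd^c(r^{-2}\varphi)$ is the K\"ahler form. Take $R_0\ge2$ to be a power of $2$. If $r$ is $(R_0,\delta_{R_0})$-good, Lemma \ref{poincare} gives $e(r)\le e(R_0r)/2+C$. In any case $e(r)\le Ce(r')$ for $r\le r'\le R_0r\le1$, by volume doubling. By Lemma \ref{scales}, the first inequality is available at all but a bounded number of the scales $R_0^{-j}$.
\end{proof}

\noindent For $k\ge1$ put $\|f\|_k^2=k^n\int_V|f|^2e^{-k\varphi}$, and let $\mathcal H_k$ be the space of $f\in\cO(V)$ for which this is finite. By Lemma \ref{remove}(d), such $f$ are locally Lipschitz on $Z$. In the metric $k\omega$, set
$$G_0=|f|^2e^{-k\varphi},\qquad G_1=|\partial f-kf\partial\varphi|^2e^{-k\varphi}.$$
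These functions are locally bounded on $Z$, and on $V$ they satisfy the standard relations $\square G_0=G_1-nG_0$ and $\square G_1\ge-C(n)G_1$. By Lemma \ref{remove}(a), ii), iv) and Lemma \ref{noncollapse}, still in the metric $k\omega$,
\begin{equation}\label{moser}
\sup_{B_1(p)}(G_0+G_1)\le C\int_{B_4(p)}G_0\qquad\text{whenever }\varphi(p)\le T.
\end{equation}

\begin{lemma}\label{peak}
Given $T$ and $\varepsilon>0$, there is a finite set of numbers $k\ge1/\varepsilon$ with the following property. For each $p$ with $\varphi(p)\le T$ there are $k$ in this set and a function $\tilde f$, supported in $B_\varepsilon(p)$, whose orthogonal projection $f$ on $\mathcal H_k$ satisfies
$$\|\tilde f\|_k\le C,\qquad\|f-\tilde f\|_k\le\varepsilon,\qquad|f(p)|^2\ge\tfrac12e^{k\varphi(p)} .$$
\end{lemma}

\begin{proof}
We choose in turn $\Lambda$ large, $R$ large and $\delta\le\delta_R$ small. By Lemma \ref{scales} there is an $(R,\delta)$-good scale $r$ in a finite set independent of $p$. In the metric $r^{-2}\omega$ let $u=r^{-2}\varphi-q$. By \eqref{good} and Lemma \ref{camp}, $\|dd^cu\|_{L^2(B_R)}\le C\sqrt\delta$ and $\cD(u,R)\le CR$. Hence
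$$\cD(u,1)\le C/R+C_R\sqrt\delta .$$
Let $\gamma$ realize $\cD(u,1)$, and pass to the metric $k\omega$ with $k=\Lambda^2/r^2$. With a $1$-Lipschitz cut-off function $\zeta$ for $B_{\Lambda-2}\subset B_{\Lambda-1}$, put
$$\tilde f=\zeta\exp\big(\Lambda^2(u+i\gamma)/2\big).$$
Then $|\tilde f|^2e^{-k\varphi}=\zeta^2e^{-\Lambda^2q}$, and $\Lambda^2q$ differs from $\dist(p,\cdot)^2/2$ by at most $\Lambda^2\delta$. So $\|\tilde f\|_k\le C$, and
$$\|\db\tilde f\|_k^2\le C\Lambda^{2n}\big(e^{-(\Lambda-2)^2/2}+\Lambda^2(1/R+C_R\sqrt\delta)^2\big)$$
is as small as we wish. Since $k\omega+\Ric\omega\ge k\omega/2$, H\"ormander's estimate on the Stein manifold $V\setminus\{g_1=0\}$, which does not require $\omega$ to be complete \cite{De}, gives $\|f-\tilde f\|_k^2\le2\|\db\tilde f\|_k^2$. By \eqref{moser}, $\sqrt{G_0}$ is uniformly Lipschitz on $B_1$. It is close to $e^{-\Lambda^2q/2}$ in $L^2(B_1)$, so by Lemma \ref{noncollapse} its value at $p$ is close to $1$. The conditions on $k$ and on the support hold because $r\le1/R$.
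\end{proof}

\noindent We can now prove Proposition \ref{sep}, using only functions in $\mathcal H=\bigcup_k\mathcal H_k$. Let $K\subset Z$ be compact, $p\notin K$ and $\varphi(p)\ge\max_K\varphi$. Apply Lemma \ref{peak} with $T=\varphi(p)$ and $\varepsilon$ small. By \eqref{moser} at the points of $K$,
$$\max_K|f|^2\le C\varepsilon^2e^{k\varphi(p)}<|f(p)|^2 .$$
When $K$ is a point, this shows that $\mathcal H$ separates points. In general it shows that the hull of $K$ lies in $\{\varphi\le\max_K\varphi\}$.

Suppose that the hull contains a sequence $p_j$ that leaves every compact set. Take $\tilde f_j$ and $f_j$ from Lemma \ref{peak} with a fixed $\varepsilon$. Passing to a subsequence, we may assume that $k$ is fixed. Then $\tilde f_j\to0$ weakly, so $f_j\to0$ weakly, and by \eqref{moser} and iii) uniformly on $K$. But $|f_j(p_j)|^2\ge1/2$, a contradiction. Hence the hull is compact. \qed

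\section{Proof of Theorem \ref{main}}

\noindent By Lemma \ref{remove}(d), applied to the components of $z$, the map $\pi$ extends continuously to $Z$. If $\pi(p)\notin A$, then $h\le\varphi+C\ell$ is bounded near $p$, and \eqref{bounds} shows that $p\in V$. Thus $Z\setminus V=\pi^{-1}(A)$. The next lemma will exclude divisors from this set.

\begin{lemma}\label{all}
Every $p\in Z$ has a neighborhood $U$ with $U\cap V\subset W_s$ for some $s$. Consequently every $f\in\cO(V)$ is locally Lipschitz on $Z$.
\end{lemma}

\begin{proof}
The second statement follows from the first by \eqref{maxW} and Lemma \ref{remove}(d). Suppose the first fails, and let $T=\varphi(p)+1$. For large $j$ we can choose $s_j\ge j$ such that $\varphi_{s_j}<T$ at some point of the connected set $B_{1/j}(p)\cap V$. This set is not contained in $W_{s_j}$, and by \eqref{bounds} $\varphi_{s_j}$ tends to $+\infty$ at the boundary of $W_{s_j}$ in $V$. So there are points $y_j\to p$ with $\varphi_{s_j}(y_j)=T$.

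For $f\in\mathcal H_k$, the inequality $\varphi_s\ge\varphi$ gives
$$\int_{W_s}|f|^2e^{-k\varphi_s}\omega_s^n=\int_{W_s}|f|^2e^{-(k-1)\varphi_s}\mu\le\int_V|f|^2e^{-k\varphi}\omega^n .$$
By Lemmas \ref{remove}(d), \ref{gradphi} and \ref{noncollapse} and by ii), iii), the functions $f$ and $\varphi_{s_j}$ are Lipschitz on the unit $\omega_{s_j}$-ball about $y_j$, uniformly in $j$. For small $r$, Lemma \ref{noncollapse} therefore provides $y_j'\in W_{s_j}$ with
$$\ell(y_j')\le C(T,r),\qquad|\varphi_{s_j}(y_j')-T|\le Cr,\qquad|f(y_j')-f(y_j)|\le C_fr\quad(f\in\mathcal H).$$
Choose $f_0\in\mathcal H$ with $f_0(p)=1$. The set $K=\{\varphi\le T+1,\ |f_0|\ge1/2\}$ is compact, since by \eqref{moser} a ball of fixed radius about any of its points carries a definite part of the norm of $f_0$. For small $r$ and large $j$ we have $y_j'\in K$. As $\ell(y_j')$ is bounded, these points stay in a compact subset of $V$, where $\varphi_{s_j}\to\varphi$ uniformly. Letting $j\to\infty$ and then $r\to0$, we obtain $p'\in K$ with $\varphi(p')=T$ and $f(p')=f(p)$ for all $f\in\mathcal H$. But $p'\ne p$, and $\mathcal H$ separates points.
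\end{proof}

\noindent We next give $Z$ a complex structure near a point $p$. By Baire's theorem, some $f_0\in\cO(V)$ is injective on the preimage in $V$ of a countable dense subset of $X^*$. Choose further functions such that $F=(z,f_0,\dots,f_m)$ omits the value $F(p)$ on the compact set $\partial B_1(p)$. For a small Euclidean ball $\mathbb B$ about $F(p)$, the map
$$F:U=B_1(p)\cap F^{-1}(\mathbb B)\longrightarrow\mathbb B$$
is proper. Let $A'\subset\mathbb B$ be the analytic set where $z\in A$. Then $F:U\cap V\to\mathbb B\setminus A'$ is a proper immersion, and by the choice of $f_0$ it has degree one onto its image. The image is analytic of pure dimension $n$, and it has finite volume because $F$ is Lipschitz on $U$. By Bishop's theorem \cite{Bi}, its closure is analytic in $\mathbb B$. Let $N$ be the normalization of the closure. Then $F$ identifies $U\cap V$ with the part $N^*$ of $N$ that lies outside $A'$.

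The functions in $\cO(V)$ are bounded on $N^*$, so they extend holomorphically to $N$. As they separate the points of $U$ and $F$ is proper, the inclusion $N^*\to U$ extends to a continuous proper surjection $N\to U$. This map is also injective. Indeed, for $p'\in U$ only finitely many points of $N$ lie over $F(p')$, and for small $r$ the connected set $B_r(p')\cap V$ lies near just one of them. So $U$ is homeomorphic to $N$, and the structure sheaf of $N$ consists of the continuous functions that are holomorphic on $V$.

These charts make $Z$ a normal complex space, in which $Z\setminus V$ is analytic. By Proposition \ref{sep}, $Z$ is Stein. If $Z\setminus V$ contained a divisor, Cartan's Theorem A would give a meromorphic function on $Z$ with a pole along it and no other poles. This contradicts Lemma \ref{all}. The theorem is thus proved when $\pi(V)\subset\subset X$.

\medskip\noindent In general, let $X^j$ be the sublevel sets of a psh exhaustion of $X$, and let $V^j$ be the component of $\pi^{-1}(X^j)$ containing a fixed point. Let $Z^j\supset V^j$ be the Stein space just constructed. In $Z^{j+1}$, the component of $\pi^{-1}(X^j)$ that contains $V^j$ is Stein and Runge, and its algebra of holomorphic functions is $\cO(V^j)$. A Stein space is determined by this algebra \cite{Fo}, so the component is $Z^j$. Therefore $Z=\bigcup Z^j$ is Stein, and it has the required properties. \qed

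\section{Applications of Theorem \ref{main}}

\begin{proof}[Proof of Corollary \ref{env}]
Let $D$ be a domain over $X^*$, and let $V$ be the maximal domain over $X^*$ to which all of $\cO(D)$ continues. Over a coordinate ball, each component of $V$ is the domain of existence of a family of functions, so it is Stein by the theorems of Cartan-Thullen and Oka. Theorem \ref{main} gives $\cO(D)=\cO(V)=\cO(Z)$.

Now let $D\subset X$ be open. We may assume that it is connected, and apply the above to $D\setminus A$. By normality, $\cO(D)=\cO(Z)$. Since $Z$ is Stein, this isomorphism comes from a holomorphic map $D\to Z$ \cite{Fo}. The map commutes with the projections to $X$, so it is injective. An injective holomorphic map between normal spaces of the same pure dimension is an open embedding.
\end{proof}

\noindent The link between envelopes and the Levi problem is due to Col\c toiu and Diederich \cite{CD}. For log terminal spaces it answers Questions 1 and 2 of \cite{Co}.

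\begin{proposition}
An open set $D\subset X$ is Stein if it is locally Stein, or if it is an increasing union of Stein open sets.
\end{proposition}

\begin{proof}
We may take $D$ connected. In both cases $V=D\setminus A$ is pseudoconvex, in the second by the Behnke-Stein theorem. So $V\subset D\subset Z$. If $U\subset X$ and $D\cap U$ are Stein, then the Stein spaces $D\cap U\subset\pi^{-1}(U)$ have the same holomorphic functions, and hence coincide. This settles the first case.

Let $D=\bigcup D_j$ as in the second case, and let $p\in Z\setminus V$. There is a finite map from a normal surface germ $(S,0)$ to $(Z,p)$ that takes $S\setminus\{0\}$ into $V$. A thin compact shell around $0$ is mapped into some $D_j$. Since $D_j$ is Stein, Hartogs' theorem on $S$ extends this to a map of the inside of the shell into $D_j$. By the identity theorem it is the given map. Hence $p\in D_j$, and $Z=D$.
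\end{proof}

\section{Generalizations}

\noindent When $K_X$ is $\mathbb Q$-Cartier, the envelope again has log terminal singularities. Indeed, a local generator of $\cO(\nu K_X)$ lifts to a generator of $\cO(\nu K_Z)$, because $\pi$ is locally biholomorphic in codimension one. Its volume form is comparable to $\mu\le\omega^n$, and so has locally finite mass on $Z$.

\medskip\noindent There is also a version over compact manifolds: for every domain $D$ over a Fano manifold $M$, $\cO(D)$ is the algebra of functions on a Stein space. To see this, contract the zero section of $K_M$. The result is a log terminal Stein space, and the pull-back to $D$ of $K_M$ minus its zero section is a domain $D'$ over the regular part. By Corollary \ref{env}, $\cO(D')=\cO(Z)$. The circle acts on $Z$, and $\cO(D)$ is the algebra of invariants, which is a Stein algebra by Heinzner's theorem \cite{He}.

\medskip\noindent Our method needs the finite mass of $\mu$ and the bounded function $\psi$ of \eqref{psi}. It does not decide whether envelopes exist in every normal Stein surface, a question raised in \cite{Co}.

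\begin{thebibliography}{99}
\bibitem{Be} R. Berman, \emph{From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem{BD} R. Berman and J.-P. Demailly, \emph{Regularity of plurisubharmonic upper envelopes in big cohomology classes}, Progr. Math. 296, Birkh\"auser, 2012.
\bibitem{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).
\bibitem{CS} F. Cavalletti and K.-T. Sturm, \emph{Local curvature-dimension condition implies measure-contraction property}, J. Funct. Anal. 262 (2012).
\bibitem{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
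\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).
\bibitem{Co} M. Col\c toiu, \emph{The Levi problem on Stein spaces with singularities. A survey}, arXiv:0905.2343.
\bibitem{CD} M. Col\c toiu and K. Diederich, \emph{On Levi's problem on complex spaces and envelopes of holomorphy}, Math. Ann. 316 (2000).
\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960).
\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
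\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).
\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{FN} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).
\bibitem{FOV} J. E. Forn\ae ss, N. \O vrelid and S. Vassiliadou, \emph{Semiglobal results for $\db$ on a complex space with arbitrary singularities}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{Fo} O. Forster, \emph{Zur Theorie der Steinschen Algebren und Moduln}, Math. Z. 97 (1967).
\bibitem{Gi} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
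\bibitem{Gr} H. Grauert, \emph{Bemerkenswerte pseudokonvexe Mannigfaltigkeiten}, Math. Z. 81 (1963).
\bibitem{Gri} A. Grigor'yan, \emph{Heat kernel and analysis on manifolds}, Amer. Math. Soc., 2009.
\bibitem{GZ} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).
\bibitem{GSS} B. Guo, J. Song and J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
\bibitem{GM} R. Guyett and R. Mc Gowan, \emph{Regularity of solutions to complex Monge-Amp\`ere equations in big classes}, arXiv:2611.23094.
\bibitem{Ha} R. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).
\bibitem{He} P. Heinzner, \emph{Geometric invariant theory on Stein spaces}, Math. Ann. 289 (1991).
\bibitem{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
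\bibitem{LPWZ} Y. Li, M. P\u aun, Z. Wang and X. Zhou, \emph{Psh variation of singular K\"ahler-Einstein metrics and invariance of plurigenera for smooth K\"ahler families}, arXiv:2610.07826.
\bibitem{LS} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022).
\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Ne} S. Nemirovski, \emph{Levi problem and semistable quotients}, arXiv:1006.4245.
\bibitem{Ra} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).
\bibitem{So} J. Song, \emph{Riemannian geometry of K\"ahler-Einstein currents II: an analytic proof of Kawamata's base point free theorem}, preprint, 2014.
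\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces III. The parabolic Harnack inequality}, J. Math. Pures Appl. 75 (1996).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces}, arXiv:2408.10747.
\bibitem{Ts} H. Tsuji, \emph{Dynamical construction of K\"ahler-Einstein metrics}, arXiv:math/0606626.
\end{thebibliography}
\end{document}
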